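\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dif}{\partial}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\bB}{\mathfrak{B}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\lk}{\mathsf{L}}
\newcommand{\OO}{\mathsf{O}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Lo}{\otimes^{\mathbf{L}}}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\ula}{\underline{\lambda}}

\title{A $p$-DG knot homology for every simple Lie algebra}
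\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a $p$-differential on Webster's link homology, for any simple Lie algebra and any labels, and prove that it is a link invariant. This categorifies the quantum invariants of knots at a prime root of unity. In simply-laced type, the homology at the root of unity with label $\lambda+p\mu$ dominates the generic homology with label $\mu$.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

Khovanov \cite{Kh} proposed to categorify quantum invariants at a prime root of unity by adding a differential with $\dif^p=0$ to a categorification at generic $q$, over a field of characteristic $p$. The homological algebra is developed in \cite{Qi14}, and such differentials on quiver Hecke algebras were found in \cite{KQ}. For links, the proposal has been realized in type $A$. Building on the Witt algebra action of \cite{KR}, the Jones polynomial was categorified at a root of unity in \cite{QS}, and the colored Jones polynomial in \cite{QRSW21,QRSW26}. See \cite{GR} for a Witt algebra action on $\mathfrak{gl}_N$ homology. These constructions rest on Soergel bimodules or foams.

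For a general simple Lie algebra one turns to Webster's link homology \cite{Web17}. Differentials on Webster algebras for $\slt$ appear in \cite{KQ,Yon}, and a Witt algebra acts on simply-laced categorified quantum groups \cite{GL}. As a step towards link homology, Qi, Sussan and Yonezawa \cite{QSY} proved the braid relations for a $p$-DG deformed Webster algebra with one black strand. A root of unity version of Webster's homology is suggested in \cite[Section 1.3]{QRSW21}, where its invariance is singled out as the difficulty.

We solve this problem in all types. Let $\g$ be a simple Lie algebra, and let $m\in\{1,2,3\}$ be the largest multiplicity of an edge in its Dynkin diagram ($m=1$ for $\slt$). Let $\Bbbk$ be a field of characteristic $p>0$ with $p\nmid m$, and put $H=\Bbbk[\dif]/(\dif^p)$ with $\deg\dif=2m$. Let $\lk$ be a framed oriented link labelled by dominant weights, possibly with one component cut open.

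\begin{thmA}
Webster's complex of $\lk$ lifts to a complex of graded $H$-modules whose class in the derived category of $H$ is an isotopy invariant. Suppose that all closed components have minuscule labels; for example, $\lk$ may be a cut-open knot with any label. Then the lift defines a finite-dimensional object $\mathcal{H}(\lk)$ of the stable category of $H$. The symbol of $\mathcal{H}(\lk)$ is the Reshetikhin--Turaev invariant of $\lk$ modulo $1+q^{2m}+\cdots+q^{2m(p-1)}$.
\end{thmA}

We do not lift Webster's isomorphisms of functors one at a time. Instead we cut $\lk$ along a bridge plane and show that the object attached to each half has exactly one $p$-DG structure.

For a knot $K$ cut open and labelled by $\lambda$, write $\mathcal{K}(K,\lambda)$ for Webster's homology and $\tau(K,\lambda)$ for the number of indecomposable summands of $\mathcal{H}(K,\lambda)$. Passing to the stable category discards all free $H$-modules, so it is not clear how much survives. Our second theorem, an analogue of Steinberg's tensor product theorem, shows that the generic homology reappears at the root of unity.

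\begin{thmB}
Let $\g$ be simply-laced. For every knot $K$ and all dominant weights $\lambda,\mu$,
\[
\tau(K,\lambda+p\mu)\ \geq\ \tau(K,\lambda)\cdot\dim\mathcal{K}(K,\mu).
\]
\end{thmB}

This has no counterpart for Euler characteristics. At a $2p$th root of unity, the normalized colored Jones polynomial is periodic in the color with period $p$ (compare \cite{KiM,Hab}), and it equals $1$ in color $p$. By contrast, for $\slt$ the homology $\mathcal{H}(K,r)$ detects the unknot for each $r\geq p$, and it grows exponentially in $r$ for each nontrivial knot (Corollary \ref{cor:detect}).

The proof of Theorem B uses deformed Webster algebras as in \cite{KLSY,QSY}. It combines the splitting of colors under deformation, known in type $A$ from \cite{RW,Wed}, with Smith theory and the Tate--Oort degeneration of $\Z/p$ to $\alpha_p$ \cite{TO}. The closest earlier result of this kind is Qi's categorified quantum Frobenius map for $\slt$ \cite{Qi16}.

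The results have limits. A closed component with a non-minuscule label can make the homology infinite-dimensional \cite[Section 8.2]{Web17}, and for such links we obtain only the first assertion of Theorem A. We do not claim equality in Theorem B, and we do not construct invariants of $3$-manifolds.

\section{Some facts about \texorpdfstring{$p$}{p}-complexes}

\subsection{The stable category}

By Rickard's theorem \cite{Ric}, the stable category of finite-dimensional $H$-modules is the quotient of their bounded derived category by the perfect complexes. Thus a complex $C$ of $H$-modules with finite-dimensional cohomology has an image in the stable category. In the graded setting, its symbol is the graded Euler characteristic of $C$ modulo the graded dimension of $H$.

Let $\tau(C)$ be the number of indecomposable summands of this image. For a module, it is the number of Jordan blocks of $\dif$ of size less than $p$. For a bounded complex $C$, it is the dimension of the Tate cohomology in any one degree, that is, of the cohomology of the totalization of
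\begin{equation}\label{eq:tate}
\cdots\xrightarrow{\ \dif\ }C\xrightarrow{\ \dif^{p-1}\ }C\xrightarrow{\ \dif\ }C\xrightarrow{\ \dif^{p-1}\ }\cdots .
\end{equation}
The number $\tau(C)$ is unchanged by shifts and by field extensions. It is positive if the Euler characteristic of $C$ is prime to $p$.

\begin{lem}\label{lem:semi}
Let $\OO\supset\Bbbk$ be a discrete valuation ring with residue field $F_0$ and fraction field $F$. Let $C$ be a bounded above complex of finite free $\OO$-modules with a chain map $\dif$ such that $\dif^p=0$. If $C\otimes F_0$ has finite-dimensional cohomology, then so has $C\otimes F$, and $\tau(C\otimes F_0)\geq\tau(C\otimes F)$.
\end{lem}
\begin{proof}
By Nakayama's lemma, $C$ has bounded cohomology. Truncating far enough to the left gives a quasi-isomorphic bounded complex of finite free modules, still with an action of $\dif$. The totalization of \eqref{eq:tate} then consists of finite free modules, and ranks of matrices can only drop under specialization.
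\end{proof}

Over a field $F$ of characteristic $p$, the group algebra of $\Z/p=\langle g\rangle$ is $F[\dif]/(\dif^p)$, where $\dif$ is any nonzero multiple of $g-1$. So $\tau$ also makes sense for complexes of representations of $\Z/p$.

\begin{lem}\label{lem:smith}
Let $C$ be a complex of representations of $\Z/p$ and $V$ a complex of vector spaces, both with finite-dimensional cohomology. Let $\Z/p$ permute the factors of $V^{\otimes p}$ cyclically. Then $\tau(C\otimes V^{\otimes p})=\tau(C)\dim \mathrm{H}^*(V)$.
\end{lem}
\begin{proof}
We may replace $V$ by $\mathrm{H}^*(V)$ and choose a homogeneous basis. The constant $p$-tuples of basis vectors span one-dimensional representations, which are trivial in characteristic $p$. The other tuples span a free module, and its tensor product with $C$ is perfect.
\end{proof}

\subsection{Unique lifts}

Let $T$ be a finite-dimensional $p$-DG algebra, that is, an algebra in graded $H$-modules, with $\dif$ primitive. A $p$-DG module is a graded module over the smash product $T\#H$. We work in the ordinary bounded above derived categories $D(T)$ and $D(T\#H)$. A \emph{lift} of an object of $D(T)$ is an object of $D(T\#H)$ which restricts to it. Derived tensor products over $T$ are computed by bar complexes. Hence a derived tensor product of lifts is a lift, with $H$ acting diagonally.

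\begin{defn}
An object $Y\in D(T)$ with finite-dimensional cohomology is \emph{rigid} if $\mathrm{Ext}^i_T(Y,Y)=0$ for $i<0$ and $\mathrm{Ext}^0_T(Y,Y)=\Bbbk$. Here all internal degrees are included.
\end{defn}

\begin{lem}\label{lem:rigid}
Any two lifts of a rigid object are isomorphic in $D(T\#H)$.
\end{lem}
\begin{proof}
For two lifts $Y,Y'$ we have $\RHom_{T\#H}(Y,Y')=\RHom_H(\Bbbk,\RHom_T(Y,Y'))$. The inner complex has no negative cohomology. So $\mathrm{Hom}_{D(T\#H)}(Y,Y')$ is the kernel of $\dif$ on $\mathrm{Ext}^0_T(Y,Y')$. This space is a line in internal degree zero, so $\dif$ kills it. Therefore an isomorphism in $D(T)$ lifts to a morphism in $D(T\#H)$, which is again a quasi-isomorphism.
\end{proof}

\section{Webster algebras}

\subsection{The \texorpdfstring{$p$}{p}-DG algebra}

Let $I$ index the simple roots. Put $c_{ij}=\alpha_i^\vee(\alpha_j)$, $\lambda^i=\alpha_i^\vee(\lambda)$, $\lambda^*=-w_0\lambda$, and $d_i=(\alpha_i,\alpha_i)/2\in\{1,m\}$. For each pair of adjacent vertices choose an order $(i,j)$ and set $P_{ij}(u,v)=u^{-c_{ij}}-v^{-c_{ji}}$. Set $P_{ij}=1$ for all other ordered pairs of distinct vertices.

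Fix dominant weights $\ula=(\lambda_1,\dots,\lambda_n)$. A \emph{word} $e$ is a sequence made of the red letters $\lambda_1,\dots,\lambda_n$, in this order, and of black letters from $I$. Let $\Pol_e$ be the polynomial ring with one variable $x_k$ for each black letter.

\begin{defn}\label{def:T}
The algebra $\tilde T=\tilde T^{\ula}$ consists of operators on $\bigoplus_e\Pol_e$. It is generated by the projections $e$, the dots $x_k$, and the following crossings of adjacent letters, where $s$ exchanges the two variables involved.
\begin{itemize}
\item Two equal black letters cross by $(x_k-x_{k+1})^{-1}(1-s)$.
\item Distinct black letters $i,j$ cross by $s$, followed by multiplication by $P_{ij}$ in their two variables.
\item A black letter $i$ crosses a red letter $\lambda$ by $1$ when moving right, and by $x^{\lambda^i}$ when moving left.
\end{itemize}
The bimodule $\tilde\bB_j$ is generated by the red crossings. These are the identity maps $\Pol_e\to\Pol_{e'}$, where $\lambda_j,\lambda_{j+1}$ are adjacent in $e$ and exchanged in $e'$.

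A word is \emph{violating} if it starts with a black letter. We obtain $T$ and $\bB_j$ from $\tilde T$ and $\tilde\bB_j$ by killing everything which factors through a violating word. When $n=2$ we write $\bB$ for $\bB_1$.
\end{defn}

These are Webster's algebras and braiding bimodules, described through their faithful polynomial representations \cite[Sections 4 and 6.1]{Web17}. Their elements are drawn as diagrams of red and black strands. They are graded, with a dot on an $i$-strand in degree $2d_i$. Red crossings have fractional degrees, so we allow fractional powers of $q$. We use left modules. Flipping diagrams upside down turns a left module $M$ into a right module $\dot M$.

Let $i_k$ be the label of the $k$th black letter, and consider the vector field
\[
\xi=\sum_k d_{i_k}\,x_k^{\,1+m/d_{i_k}}\frac{\partial}{\partial x_k}\qquad\text{on }\Pol_e .
\]
In simply-laced type, $\xi=\sum_k x_k^2\,\partial/\partial x_k$.

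\begin{prop}\label{prop:dif}
The commutator $\dif=[\xi,-]$ makes $\tilde T$ and $T$ into $p$-DG algebras, and $\tilde\bB_j$ and $\bB_j$ into $p$-DG bimodules. It satisfies the Leibniz rule for horizontal concatenation.
\end{prop}
\begin{proof}
The field $\xi$ commutes with $s$, with the projections and with the red crossings. For $f=x^{\lambda^i}$, $f=x_k-x_{k+1}$ (equal labels) and $f=P_{ij}$, the polynomial $\xi(f)$ is divisible by $f$. For a multiple edge this reads $\xi(u^m-v)=m(u^m+v)(u^m-v)$. Hence $\dif$ sends each crossing to a polynomial multiple of itself, and the polynomial involves only the strands which cross. Since $\dif$ kills the idempotents, it descends to the quotients.

Finally $\dif^p=[\xi^p,-]$, and $\xi^p$ is a derivation. With $r=m/d_i$, it sends a variable $x$ of label $i$ to $d_i^p\prod_{j=0}^{p-1}(1+jr)\,x^{1+pr}$. This is zero because $p\nmid r$.
\end{proof}

For $\slt$ with one black strand, this is the differential of \cite{QSY} with the red dots set to zero.

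\subsection{A basis}

For each permutation of the letters which keeps the red ones in order, choose a diagram with the least number of crossings. These diagrams, multiplied by monomials in the dots, form a basis of $\tilde T$. The same holds for $\tilde\bB_j$, using the permutations which exchange only the $j$th and $(j+1)$st red letters \cite[Sections 4 and 6.1]{Web17}.

For modules $M$ and $N$ over two algebras $\tilde T$, let $M\circ N$ be induced from $M\boxtimes N$ along horizontal concatenation. By the basis theorem, $M\circ N$ is a direct sum of word spaces of $M\boxtimes N$, indexed by the shuffles which keep the red letters in order. So $\circ$ is exact and associative. If $M$ and $N$ are killed by the violating words, then so is $M\circ N$, and $\circ$ is Webster's standardization functor. By Proposition \ref{prop:dif}, a product of $p$-DG modules is a $p$-DG module. The same definitions apply to right modules.

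\begin{lem}\label{lem:local}
Consider modules killed by the violating words.
\begin{enumerate}
\item If $M$ carries exactly the red strands $j$ and $j+1$, there is a natural isomorphism
\[
\bB_j\otimes_T(M'\circ M\circ M'')\cong M'\circ(\bB\otimes_T M)\circ M''.
\]
\item Let $M_1$ and $M_2$ each carry one red strand. In every word of $\bB\otimes_T(M_1\circ M_2)$, the black letters coming from $M_1$ lie to the right of both red letters.
\end{enumerate}
\end{lem}
\begin{proof}
Take a basis diagram of $\tilde\bB_j$ whose top word is violating. We may choose it so that the black strand ending at the top left moves to the far left before any other crossing occurs. It then passes through a violating word below the red crossing. Hence $\bB_j=\tilde\bB_j\otimes_{\tilde T}T$.

For (1), factor each permutation into a permutation of the three blocks separately, followed by a shuffle. The red crossing belongs to the middle block, and the basis theorem gives the isomorphism. For (2), the same factorization with two blocks shows that the module is spanned by shuffles applied to $M_1\boxtimes M_2$. The black letters of $M_1$ start to the right of its red letter and stay there. That red letter ends in the second position among the red ones.
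\end{proof}

\subsection{Bimodules and tangle functors}

Write $A_\lambda=T^{(\lambda)}$. For a sequence $\ula$, put $\bA=A_{\lambda_1}\otimes\cdots\otimes A_{\lambda_n}$, and let $S=A_{\lambda_1}\circ\cdots\circ A_{\lambda_n}$, a $(T,\bA)$-bimodule. We use the following results of \cite{Web17}. Grading shifts are omitted.

\begin{enumerate}
\item[(W1)] (Sections 3 and 4.) The algebra $T$ is finite-dimensional. Adding a black strand $i$ on the far right defines an induction functor $\fF_i$ and a restriction functor $\fE_i$. They are exact and biadjoint. The ungraded split Grothendieck group, tensored with $\mathbb{C}$, is $V_{\lambda_1}\otimes\cdots\otimes V_{\lambda_n}$. The class $v_e$ of $Te$ is obtained by reading $e$ from the left, tensoring with a highest weight vector at each red letter and applying $F_i$ at each black letter $i$. Moreover $\dim eTe'=\langle v_e,v_{e'}\rangle$, for the product of the Shapovalov forms.

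\item[(W2)] (Section 5.) The algebra $T$ is standardly stratified. Thus $\dot S\Lo_TS\cong\bA$, and the bimodule $T$ has a finite filtration by summands of $S\otimes_{\bA}\dot S$. The summand of $S$ with prescribed black letters after each red letter has a finite projective resolution, involving only words in which the black letters are distributed in that way or further to the left. The module $\fF_i(M\circ N)$ has a natural filtration with subquotients $\fF_iM\circ N$ and $M\circ\fF_iN$, and likewise for $\fE_i$.

\item[(W3)] (Section 6.) The functor $\bB_j\Lo_T-$ is an equivalence which commutes with $\fE_i$ and $\fF_i$. On ungraded Grothendieck groups it exchanges two tensor factors. On either side, $\bB_j$ is filtered by summands of the standard module. Flipping $\bB_j$ gives the bimodule $\bB_j$ for the exchanged labels.

\item[(W4)] (Sections 7 and 8.) A labelled, framed, oriented tangle $t$ has a functor $\Psi(t)$, which up to isomorphism depends only on the isotopy class and which categorifies the Reshetikhin--Turaev map. Downward strands carry dual labels. Crossings of one sign act by $\bB_j\Lo_T-$, and framing twists act by shifts. There is a simple $T^{(\lambda,\lambda^*)}$-module $L=L_\lambda$ of weight zero killed by all $\fE_i$. A cup on the far right acts by $M\mapsto M\circ L=\mathfrak{K}\otimes_TM$, where $\mathfrak{K}=T\circ L$, and a cap on the far right acts by $\dot{\mathfrak{K}}\Lo_T-$.
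\end{enumerate}

The ribbon element in (W4) is the one chosen in \cite{Web17}. The choice affects the invariants only by a sign.

The algebra $A_\lambda$ has one block for each weight of $V_\lambda$. An extremal weight vector is obtained from the highest one by a monomial in divided powers, and has norm one. So by (W1) each extremal block is a matrix algebra over $\Bbbk$. In particular, $A_\lambda$ is split semisimple if $\lambda$ is minuscule. Let $v$ and $v_-$ be the simple modules of highest and lowest weight.

Concretely, let $F_{i_r}^{(a_r)}\cdots F_{i_1}^{(a_1)}$ be such a monomial for the lowest weight. On the word $\lambda\, i_1^{a_1}\cdots i_r^{a_r}$, let $\psi$ be the product of the longest divided differences in the $r$ groups of variables. It generates the same left ideal as the divided power idempotent. So $v_-\cong A_\lambda\psi$, and similarly $\dot v_-\cong\psi A_\lambda$.

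\begin{lem}\label{lem:X}
The module $X=v\circ L\circ\cdots\circ L$, in which the factors may have different labels, is rigid and has a $p$-DG structure. The same holds for $\dot X$, and when the factor $v$ is omitted. The bimodule $\mathfrak{K}$ has a $p$-DG structure.
\end{lem}
\begin{proof}
Let $e_0$ be the sum of the words ending in the red letter $\lambda^*$. Since $\fE_iL=0$ for all $i$, we have $L=e_0L$. By the basis theorem, $e_0\tilde T^{(\lambda,\lambda^*)}e_0=\tilde T^{(\lambda)}$. Thus $L$ is $v_-$, with an element $t$ acting through $e_0te_0$.

The operator $\psi$ is an antisymmetrizer divided by a product $\Delta$ of Vandermonde determinants. So $\dif\psi=-(\xi\Delta/\Delta)\psi$, where $\xi\Delta/\Delta$ is a polynomial symmetric in each group, and therefore commutes with $\psi$. Hence $A_\lambda\psi$ and $\psi A_\lambda$ are stable under $\dif$. This gives $p$-DG structures on $L$ and $\dot L$, and so on $X$, $\dot X$ and $\mathfrak{K}$.

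A module has no negative self-extensions. In a nontrivial shuffle, some black letter moves to the right past the first red letter of a later factor, and no black letter can move left past the first red letter of its own factor. So the generating subspace $v\boxtimes L\boxtimes\cdots\boxtimes L$ of $X$ is a sum of word spaces. Every endomorphism of $X$ preserves it, and acts on it by a scalar because the factors are absolutely simple.
\end{proof}

\section{Link invariant}

\subsection{Bridge positions}

We view $\lk$ as a nonempty tangle in $\mathbb{R}^2\times[0,1]$. It has either no endpoints, or one at the bottom and one at the top. Webster's complex is $\Psi(\lk)(\Bbbk)$ in the first case and $\Psi(\lk)(v)$ in the second. Both are complexes of graded vector spaces, since the highest weight block is $\Bbbk$. We use the notation of the second case; in the first, omit $v$.

We say that $\lk$ is in \emph{bridge position} if the height is a Morse function on it and some level separates the minima below from the maxima above. Cutting at this level, with the points of intersection moved onto a line, gives a \emph{bridge decomposition} $\lk=b\,a$. The lower half $a$ has no maxima, and the upper half $b$ has no minima.

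For closed links, the next lemma is Birman's theorem \cite{Bir}. We give a proof which allows an open strand.

\begin{lem}\label{lem:birman}
Any two bridge decompositions of $\lk$ are related by a sequence of the following moves and their inverses.
\begin{enumerate}
\item An isotopy of $a$ or of $b$ fixing the endpoints.
\item The transfer of a crossing or a framing twist from the bottom of $b$ to the top of $a$.
\item The replacement of $(b,a)$ by $(b\,c,\,u\,a)$. Here $u$ is a cup on the far right, and $c$ is the cap joining its left end to the last strand of $a$.
\end{enumerate}
\end{lem}
\begin{proof}
An isotopy through bridge positions changes $(b,a)$ by moves (1) and (2). Given any Morse position, choose disjoint ascending arcs, called whiskers, from the maxima to a thin collar of the top plane. They should not meet $\lk$ elsewhere. Pulling the maxima up along the whiskers gives a bridge position. If $\lk$ was already in bridge position, this is an isotopy through bridge positions.

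We claim that the result does not depend on the whiskers, up to isotopy through bridge positions. Treat the maxima in order of decreasing height, and suppose that those above a maximum $M$ have been pulled up. Between $M$ and the collar, the only critical points are now minima. Choose a vector field there which is tangent to the tangle and points upwards, except that it vanishes at the minima. Arrange that the points flowing into a given minimum form a single curve. A generic whisker at $M$ misses these curves. Follow the whisker up to height $t$, and then follow the flow. As $t$ varies, this deforms the whisker into a flow line through ascending arcs disjoint from the tangle. So any two whiskers at $M$ are isotopic through whiskers. Extend the isotopy to a level-preserving ambient isotopy, which carries along the whiskers of the lower maxima. The claim follows by induction.

A generic isotopy of $\lk$ passes through Morse positions, apart from finitely many births and deaths of a pair of critical points. Away from these moments, whiskers can be chosen continuously for a short time, so nothing changes by the claim. At a birth, choose the whisker of the new maximum parallel to the strand on which it was born, and then parallel to the whisker at the top of that strand, if there is one. The bridge position then changes by a zigzag on that strand. Slide the zigzag to the cutting level and use (2) to bring it to the far right. This is move (3).
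\end{proof}

\subsection{Invariance}

Up to framing, a lower half $a$ is isotopic to a braid placed above a row of cups, with the open strand on the left. A full twist of all strands changes such a row only by framing. So, after multiplying by full twists, we may assume that all crossings of the braid act by the bimodules $\bB_j$. By (W4), the object $Y_a=\Psi(a)(v)$ is a shift of
\[
\bB_{j_r}\Lo_T\cdots\Lo_T\bB_{j_1}\Lo_TX .
\]
It is rigid by Lemma \ref{lem:X} and (W3), and this formula provides a lift. By Lemma \ref{lem:rigid} the lift $\hat Y_a$ is unique. Hence it depends only on the isotopy class of $a$.

In the same way, $\Psi(b)$ is the derived tensor product with a rigid complex $Z_b$ of right modules, which has a unique lift $\hat Z_b$. Note that the functor $\Psi(b)$ determines $Z_b$. Indeed, suppose that $Z\Lo_T-\cong\Psi(b)$. Evaluating at $T$ shows that $Z$ has bounded cohomology. The linear dual of $Z$ then represents the linear dual of $\Psi(b)$ on the bounded derived category, and Yoneda's lemma applies.

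\begin{prop}\label{prop:inv}
The object $\hat Z_b\Lo_T\hat Y_a$ of $D(H)$ is a lift of Webster's complex. Up to isomorphism, it does not depend on the bridge decomposition.
\end{prop}
\begin{proof}
The first statement holds by construction. For the second we use Lemma \ref{lem:birman}. Move (1) has been dealt with, and framing twists only transfer shifts.

Let $\sigma$ be a crossing which acts by $\bB_j$. Then $\bB_j\Lo_T\hat Y_a$ is a lift of $Y_{\sigma a}$, and $\hat Z_b\Lo_T\bB_j$ is a lift of $Z_{b\sigma}$. By uniqueness,
\[
\hat Z_{b\sigma}\Lo_T\hat Y_a\cong\hat Z_b\Lo_T\bB_j\Lo_T\hat Y_a\cong\hat Z_b\Lo_T\hat Y_{\sigma a}.
\]
Reading this backwards handles $\sigma^{-1}$.

For move (3), shift $\mathfrak{K}$ so that it represents $\Psi(u)$. Then $\mathfrak{K}\Lo_T\hat Y_a$ is a lift of $Y_{ua}$. The tangle $b\,c\,u$ is isotopic to $b$, so $\hat Z_{bc}\Lo_T\mathfrak{K}$ is a lift of $Z_b$. By uniqueness again,
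\[
\hat Z_{bc}\Lo_T\hat Y_{ua}\cong\hat Z_{bc}\Lo_T\mathfrak{K}\Lo_T\hat Y_a\cong\hat Z_b\Lo_T\hat Y_a .\qedhere
\]
\end{proof}

Up to shift, the invariant is therefore computed by any expression
\begin{equation}\label{eq:plat}
\dot X'\Lo_T\bB_{j_r}\Lo_T\cdots\Lo_T\bB_{j_1}\Lo_TX
\end{equation}
coming from a plat presentation of $\lk$ with crossings of one sign. Here $X$ and $X'$ are the modules of Lemma \ref{lem:X} for the cups and the caps.

\subsection{Compactness}

To pass to the stable category, we need \eqref{eq:plat} to have finite-dimensional cohomology. For finiteness of reduced homologies in type $A$, compare \cite{Wed}. Our argument imitates the computation of quantum invariants by sliding beads along a knot. In this subsection we forget gradings and differentials.

Using the flip, regard all actions of the algebras $A_\lambda$ on a complex as left actions, and call them its \emph{legs}. To \emph{contract} two legs with the same label is to take the derived tensor product over $A_\lambda$, or Hochschild homology if both legs belong to one complex. A \emph{bead} is a complex with two legs which is perfect over each of them. Contracting a bead with a bead gives a bead, and contracting it with a perfect complex gives a perfect complex. Applying $\fE_i$ or $\fF_i$ to one leg of a bead gives a bead.

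Write $\langle\,\cdot\,\rangle$ for the thick subcategory generated by a class of objects. By (W2), any complex $N$ with an action of $T$, and possibly further legs, satisfies
\begin{equation}\label{eq:dev}
N\in\big\langle S\otimes_{\bA}(\dot S\Lo_TN)\big\rangle .
\end{equation}
For two red strands, define
\[
\mathsf{C}=\dot S\Lo_TL,\qquad\mathsf{R}=\dot S\Lo_T\bB\Lo_TS .
\]
The complex $\mathsf{C}$ has two legs. The complex $\mathsf{R}$ has four, one at each end of the two strands of a crossing.

\begin{lem}\label{lem:bead}
\begin{enumerate}
\item The complex $\mathsf{C}$ is a bead.
\item Contract any one leg of $\mathsf{R}$ with a perfect complex. The result lies in $\langle P\boxtimes B\rangle$, where $P$ runs over projective modules at the other end of the same strand and $B$ runs over beads on the other strand.
\end{enumerate}
\end{lem}
\begin{proof}
Every projective $A_\lambda$-module is a summand of a sum of modules $\fF_{i_1}\cdots\fF_{i_r}v$. It is also a summand of a sum of modules $\fE_{i_1}\cdots\fE_{i_r}v_-$. To see this, note that by irreducibility of $V_\lambda$ some product of the $\fF_i$ takes any given simple module to a nonzero module of lowest weight, and use adjunction.

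(1) The complex $\mathsf{C}$ has finite-dimensional cohomology since $\dot S$ is perfect over $T$. We show that $(\dot P\circ\dot B)\Lo_TL$ is perfect over its remaining leg, for all projectives $P$ and all beads $B$. If $P=v$, the second leg of $\mathsf{C}$ lies in the lowest weight block, because $L$ has weight zero. That block is semisimple, so the claim holds.

Since $\fE_iL=0$, the derived tensor product of $L$ with the flip of $\fF_i(P\circ B)$ vanishes. By (W2), the complexes for the pairs $(\fF_iP,B)$ and $(P,\fF_iB)$ therefore agree up to shift. The claim follows by induction. Taking regular modules for $P$ and $B$ shows that $\mathsf{C}$ is perfect over its second leg. The argument for the first leg is the same, with the two factors exchanged.

(2) By flipping, it suffices to treat the bottom legs. By (W2) and (W3), $\mathsf{R}$ is perfect over its two top legs together, and over its two bottom legs together. Also $\bB\Lo_TS=\bB\otimes_TS$.

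Consider a nonzero summand of $\mathsf{R}$ with a fixed weight on each leg. Resolve $\dot S$ as in (W2) and apply Lemma \ref{lem:local}(2). We find that the strand starting at the bottom left can only gain black letters on its way up. The other strand can only lose them.

So if the second bottom leg is contracted with $v$, the corresponding top leg lies in the highest weight block. The result is then $v\boxtimes B_0$ for a bead $B_0$. Let $\mathcal{G}=\langle P\circ B\rangle$, with $P$ projective and $B$ a bead. By \eqref{eq:dev}, we have $\bB\Lo_T(B\circ v)\in\mathcal{G}$ for every bead $B$.

By (W2), $\mathcal{G}$ is stable under $\fF_i$. Apply $\bB\Lo_T-$ to the filtration of $\fF_i(B\circ P)$ and use (W3). If $\bB\Lo_T(B\circ P)\in\mathcal{G}$ for all $B$, it follows that $\bB\Lo_T(B\circ\fF_iP)\in\mathcal{G}$ for all $B$. So this holds for every projective. Applying $\dot S\Lo_T-$ proves the statement for the second leg.

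If the first bottom leg is contracted with $v_-$, the corresponding top leg lies in the lowest weight block, which is a matrix algebra. The result is $B_0\boxtimes v_-$ for a bead $B_0$. Now repeat the argument with $\fE_i$ in place of $\fF_i$.
\end{proof}

\begin{prop}\label{prop:finite}
If every closed component of $\lk$ has a minuscule label, then \eqref{eq:plat} has finite-dimensional cohomology.
\end{prop}
\begin{proof}
By \eqref{eq:dev} applied to $L$, we have $X\in\langle S\otimes_{\bA}(v\boxtimes\mathsf{C}\boxtimes\cdots\boxtimes\mathsf{C})\rangle$, and similarly for $X'$. By (W2) and (W3), $\bB_j\Lo_TS=\bB_j\otimes_TS$. Lemma \ref{lem:local}(1) and \eqref{eq:dev} then give $\bB_j\Lo_TS\in\langle S\otimes_{\bA}\mathsf{R}_j\rangle$ as bimodules. Here $\mathsf{R}_j$ is $\mathsf{R}$ on the strands $j,j+1$ and the regular bimodule on the others.

Since $\dot S\Lo_TS\cong\bA$, it follows that \eqref{eq:plat} lies in the thick subcategory generated by the following complex. Place $\mathsf{R}$ at each crossing of the plat, $\mathsf{C}$ at each cup and cap, and $v$ at each endpoint, and contract along all edges.

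More generally, take any diagram of an arc and some closed curves, with $\mathsf{R}$ at the crossings, some beads along the edges, and perfect complexes at the two ends of the arc. Assume that the closed curves have minuscule labels. We show that the contraction has finite-dimensional cohomology, by induction first on the number of crossings and then on the number of beads.

Follow the arc from one end to the next vertex. If this is a bead, absorb it into the perfect complex at the end. If it is a crossing, use Lemma \ref{lem:bead}(2) and the exactness of contraction to reduce to diagrams with one crossing fewer. If it is the other end, the arc contributes a finite-dimensional factor. What remains then, or when there is no arc, is a contraction of finite-dimensional complexes over split semisimple algebras, which is finite-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem A]
The lift and its invariance are given by Proposition \ref{prop:inv}. Under the hypothesis on closed components, Proposition \ref{prop:finite} shows that the lift has an image $\mathcal{H}(\lk)$ in the stable category of finite-dimensional modules. Its symbol is the graded Euler characteristic modulo the graded dimension of $H$. This Euler characteristic is the Reshetikhin--Turaev invariant by (W4).
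\end{proof}

Since $p\nmid m$, the symbol specializes to the quantum invariant at any $q$ such that $q^2$ is a primitive $p$th root of unity.

\begin{rem}
The differential on homology is not zero in general. Let $\g$ be simply-laced and let $K$ have label $p\mu$. The vector field $\eta=\sum_k\partial/\partial x_k$ of \cite{EQ} then commutes with all crossings, so it also acts on \eqref{eq:plat}. The commutator with $[\eta,\xi]=2\sum_kx_k\,\partial/\partial x_k$ measures the polynomial degree of an operator. On an operator from $\Pol_e$ to $\Pol_{e'}$, this differs from Webster's degree by $h(e')-h(e)$ for a function $h$ on words, plus a constant for each red crossing. The terms involving $h$ cancel in \eqref{eq:plat}. Thus $[\eta,\dif]$ acts on homology by the degree plus a constant.

If $\dif$ acts by zero, all exponents in the quantum invariant must therefore be congruent modulo $p$. For the trefoil with $\slt$-label $p$, two of the exponents differ by $2p+2$. So $\dif\neq0$ in this case for every odd $p$.
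\end{rem}

\section{Deformed Webster algebras}

From now on $\g$ is simply-laced, and we ignore gradings.

\subsection{Splitting the labels}

Let $\OO\supset\Bbbk$ be a field or a discrete valuation ring. A \emph{divisor} is a finite formal sum $\Lambda=\sum_a\lambda_a[a]$, with $a\in\OO$ and $\lambda_a$ dominant. Its dual is $\Lambda^*=\sum_a\lambda_a^*[a]$. Label the red strands by divisors, and in Definition \ref{def:T} replace $x^{\lambda^i}$ by
\[
f_i(x)=\prod_a(x-a)^{\lambda_a^i}.
\]
This gives the deformed Webster algebras of \cite{KLSY,QSY}, for general $\g$ and with the red dots specialized.

The basis theorem holds over $\OO$ with the same proof. The local relations, which change only in their polynomial coefficients, show that the diagrams span. Their leading terms involve distinct permutations, so they are independent. In particular, all our definitions commute with base change.

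The following splitting is of a standard kind; compare \cite{Web16b}. Write $T^a$ and $\bB_j^a$ for the undeformed algebra and bimodule whose red labels are the coefficients of $[a]$.

\begin{lem}\label{lem:split}
Over a field, $T$ is Morita equivalent to $\bigotimes_aT^a$. The equivalence takes $\bB_j$ to $\boxtimes_a\bB_j^a$ and is compatible with $\circ$. It is also compatible with any derivation or automorphism of $T$ induced by applying one vector field or one substitution to all variables.
\end{lem}
\begin{proof}
The algebra $\tilde T$ is finite over its central subalgebra of symmetric polynomials, for each fixed collection of black letters. After extending the field, complete at a maximal ideal of this subalgebra. Each word then splits into idempotents $e$ in which every black letter has a location $a$. The corresponding summand of the polynomial representation is a ring of power series in the $x_k-a_k$.

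Let $e^a$ be obtained from $e$ by keeping the red letters and the black letters located at $a$. The ring for $e$ is the completed tensor product of the rings for the $e^a$. Under this identification, exchanging two black letters with different locations is the identity map. This map lies in the completed algebra, and together with the power series it generates their crossing, because $x_k-x_{k+1}$ and $P_{ij}$ are units there.

Every other crossing is a unit times a crossing for one of the $T^a$, written in the variables $x-a$. Here we use that $P_{ij}$ is invariant under translation. So the operators from $e$ to $e'$ are exactly the completed tensor products of operators from $e^a$ to $e'^a$. The same holds for $\tilde\bB_j$.

Every tuple of words $(e^a)$ with the given black letters and locations occurs, and $e$ is violating exactly when some $e^a$ is. At a point where all red labels vanish, black strands pass freely to the left, so no black letter can be located there. Hence $T$ is supported at finitely many maximal ideals, all defined over the original field, and we obtain the equivalence. The compatibilities hold because it comes from identifying the polynomial representations.
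\end{proof}

\begin{lem}\label{lem:flat}
Over a discrete valuation ring $\OO$, the algebra $T$ and the bimodules $\bB_j$ are finite free $\OO$-modules. So is $L=A_\Lambda\psi$, where $\psi$ is formed for the weight $\sum_a\lambda_a$. Moreover $L$ is a $T^{(\Lambda,\Lambda^*)}$-module, and in each fiber it corresponds to $\boxtimes_aL_{\lambda_a}$. The same holds for $\dot L=\psi A_\Lambda$.
\end{lem}
\begin{proof}
By the proof of Lemma \ref{lem:split}, in every fiber all dots are located at points of the divisors. So a power of $\prod_a(x_k-a)$ vanishes in $T$. Hence $T$ and $\bB_j$ are finite over $\OO$.

Embed each $V_\lambda$ in $\bigotimes_aV_{\lambda_a}$ by matching highest weight vectors. These embeddings are isometries and commute with exchanging red strands. They send $v_e$ to the sum of the vectors $\bigotimes_av_{e^a}$ over all choices of locations. By Lemma \ref{lem:split}, (W1) and (W3), in both fibers we get
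\[
\dim eTe'=\langle v_e,v_{e'}\rangle,\qquad\dim e\bB_je'=\langle v_e,s_jv_{e'}\rangle,
\]
where $s_j$ exchanges two tensor factors. So $T$ and $\bB_j$ are free.

The module $L$ is a summand of $A_\Lambda$, hence free. Its endomorphism ring has rank one, by the first formula. In each fiber, the lowest weight block of $A_\Lambda$ corresponds to the tensor product of the lowest weight blocks of the $A_{\lambda_a}$. So the fiber of $L$ is its unique simple module, and is the restriction of the $T^{(\Lambda,\Lambda^*)}$-module corresponding to $\boxtimes_aL_{\lambda_a}$.

Let $e_0$ be as in Lemma \ref{lem:X}. It follows that $e_0\tilde T(1-e_0)\tilde Te_0$ kills the generic fiber of $L$, and hence kills $L$. Thus $L$ extends by zero on the other words to a $T^{(\Lambda,\Lambda^*)}$-module.
\end{proof}

Fix a plat presentation of a cut-open knot $K$ as in \eqref{eq:plat}. Label its upward strands by $\Lambda$ and its downward strands by $\Lambda^*$, and let $C(\Lambda)$ be the bar complex computing \eqref{eq:plat}. By Lemma \ref{lem:flat}, it is a bounded above complex of finite free $\OO$-modules, and its formation commutes with base change. Over a field, Lemma \ref{lem:split} gives
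\begin{equation}\label{eq:split}
C(\Lambda)\simeq\bigotimes_aC(\lambda_a[a]).
\end{equation}
After translation, the factor at $a$ is Webster's complex of $K$ with label $\lambda_a$.

Suppose that $H$ or $\Z/p$ acts through a vector field or a substitution as in Lemma \ref{lem:split}. Then \eqref{eq:split} is equivariant, with $\Z/p$ possibly permuting the factors. Indeed, Lemma \ref{lem:split} covers the algebras and bimodules. On the absolutely simple modules $L$ and $\dot L$, two equivariant structures differ by a character of $H$ or of $\Z/p$, and all such characters are trivial.

\subsection{The Frobenius inequality}

\begin{proof}[Proof of Theorem B]
We deform in two steps. The first separates $p\mu$ from $\lambda$, and the second separates $p\mu$ into $p$ copies of $\mu$.

First take $\OO=\Bbbk[[z]]$, with fraction field $F$, and $\Lambda=\lambda[0]+p\mu[z]$. Then $f_i=x^{\lambda^i}(x^p-z^p)^{\mu^i}$, so that $\xi(f_i)=\lambda^ixf_i$. As in Proposition \ref{prop:dif} and Lemma \ref{lem:X}, the differential $\dif$ acts on $C(\Lambda)$. The special fiber is the $p$-DG complex of $K$ with label $\lambda+p\mu$, which has finite-dimensional cohomology. By \eqref{eq:split}, the generic fiber is $C_0\otimes C(p\mu[z])$, where $C_0$ is the $p$-DG complex of $K$ with label $\lambda$, extended to $F$. We replace $C_0$ by a finite-dimensional model. Lemma \ref{lem:semi} gives
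\begin{equation}\label{eq:step1}
\tau(K,\lambda+p\mu)\geq\tau\big(C_0\otimes C(p\mu[z])\big).
\end{equation}

Next take $\OO=F[[\epsilon]]$, and let
\[
\Lambda'=\sum_{j\in\Z/p}\mu[w_j],\qquad w_j=\frac{z}{1-j\epsilon z}.
\]
Let $g$ be the substitution $x_k\mapsto x_k/(1-\epsilon x_k)$ in all variables. It has order $p$, and $g\equiv1+\epsilon\xi$ modulo $\epsilon^2$. To define it, we invert the polynomials $1-j\epsilon x_k$. This does not change $T$, which is finite over $\OO$. We have
\[
g(x-y)=\frac{x-y}{(1-\epsilon x)(1-\epsilon y)},\qquad
g(x-w_j)=\frac{1+\epsilon w_j}{1-\epsilon x}\,(x-w_{j-1}).
\]
So conjugation by $g$ multiplies each crossing by a unit. It multiplies $\psi$ by a unit which is symmetric in each group of variables. Therefore $\Z/p$ acts on $T$, $\bB_j$, $L$ and $\dot L$, and hence on $C(\Lambda')$. This action is trivial modulo $\epsilon$.

Let $g$ act on $C_0\otimes_F\OO$ by $1+\epsilon\dif$, whose $p$th power is $1$. Let it act diagonally on
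\[
C=C_0\otimes_FC(\Lambda').
\]
Then $\dif_\epsilon=(g-1)/\epsilon$ is a chain map of $C$, and $\dif_\epsilon^p=(g^p-1)/\epsilon^p=0$. The special fiber of $(C,\dif_\epsilon)$ is $C_0\otimes C(p\mu[z])$, with the tensor product differential.

In the generic fiber, the points $w_j$ are distinct and $g$ permutes them cyclically. Use the powers of $g$ to identify the $p$ factors in \eqref{eq:split}. The generic fiber becomes $C_0\otimes V^{\otimes p}$, where $V$ is Webster's complex of $K$ with label $\mu$, and $g$ permutes the copies of $V$ cyclically. On $C_0$, the operator $\dif_\epsilon$ is the original differential. Lemmas \ref{lem:semi} and \ref{lem:smith} now give
\[
\tau\big(C_0\otimes C(p\mu[z])\big)\geq\tau(C_0\otimes V^{\otimes p})=\tau(K,\lambda)\dim\mathcal{K}(K,\mu).
\]
Together with \eqref{eq:step1}, this proves the theorem.
\end{proof}

The normalized quantum invariant of a knot equals $\pm1$ at $q=1$, so $\tau(K,\lambda)\geq1$ always. Consequently, in simply-laced type, $\tau(K,\lambda+sp\mu)$ grows exponentially in $s$ whenever the quantum invariant of $K$ with label $\mu$ is not a monomial. For $\slt$ we can say more.

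\begin{cor}\label{cor:detect}
Let $\g=\slt$, and let $\kappa(K)$ be the dimension of the reduced Khovanov homology of $K$ over $\Bbbk$. For all $r,s\geq0$,
\[
\tau(K,r+ps)\geq\tau(K,r)\,\kappa(K)^s .
\]
In particular, for any fixed $r\geq p$, the knot $K$ is trivial if and only if $\tau(K,r)=1$.
\end{cor}
\begin{proof}
For the label $1$, Webster's tangle functors are obtained from Bar-Natan's complexes \cite{Web16a}. A dot on the open strand acts by zero on the highest weight block, for degree reasons. Hence $\dim\mathcal{K}(K,1)=\kappa(K)$. Now apply Theorem B $s$ times with $\mu=1$.

By the theorem of Kronheimer and Mrowka \cite{KM}, the reduced Khovanov homology of a nontrivial knot has rank greater than one. So $\kappa(K)>1$ by the universal coefficient theorem. For the trivial knot, the complex is one-dimensional with every label.
\end{proof}

\addcontentsline{toc}{section}{References}
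\begin{thebibliography}{QRSW26}

\bibitem[Bir76]{Bir} J.~Birman. On the stable equivalence of plat representations of knots and links. \emph{Canad. J. Math.}, 28:264--290, 1976.

\bibitem[EQ21]{EQ} B.~Elias and Y.~Qi. Actions of $\slt$ on algebras appearing in categorification. arXiv:2103.00048.

\bibitem[GL25]{GL} J.~Grlj and A.~Lauda. Action of the Witt algebra on categorified quantum groups. arXiv:2507.01877.

\bibitem[GR25]{GR} A.~Gu\'erin and F.~Roz. An action of the Witt algebra on Khovanov--Rozansky homology. arXiv:2501.19096.

\bibitem[Hab08]{Hab} K.~Habiro. A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres. \emph{Invent. Math.}, 171:1--81, 2008.

\bibitem[Kho16]{Kh} M.~Khovanov. Hopfological algebra and categorification at a root of unity: the first steps. \emph{J. Knot Theory Ramifications}, 25(3), 2016.

\bibitem[KLSY18]{KLSY} M.~Khovanov, A.~Lauda, J.~Sussan, and Y.~Yonezawa. Braid group actions from categorical symmetric Howe duality on deformed Webster algebras. arXiv:1802.05358.

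\bibitem[KQ15]{KQ} M.~Khovanov and Y.~Qi. An approach to categorification of some small quantum groups. \emph{Quantum Topol.}, 6:185--311, 2015.

\bibitem[KR16]{KR} M.~Khovanov and L.~Rozansky. Positive half of the Witt algebra acts on triply graded link homology. \emph{Quantum Topol.}, 7:737--795, 2016.

\bibitem[KiM91]{KiM} R.~Kirby and P.~Melvin. The 3-manifold invariants of Witten and Reshetikhin--Turaev for $\mathrm{sl}(2,\mathbf{C})$. \emph{Invent. Math.}, 105:473--545, 1991.

\bibitem[KM11]{KM} P.~Kronheimer and T.~Mrowka. Khovanov homology is an unknot-detector. \emph{Publ. Math. IH\'ES}, 113:97--208, 2011.

\bibitem[Qi14]{Qi14} Y.~Qi. Hopfological algebra. \emph{Compos. Math.}, 150:1--45, 2014.

\bibitem[Qi16]{Qi16} Y.~Qi. A categorification of a quantum Frobenius map. Preprint, 2016.

\bibitem[QRSW21]{QRSW21} Y.~Qi, L.-H.~Robert, J.~Sussan, and E.~Wagner. A categorification of the colored Jones polynomial at a root of unity. arXiv:2111.13195.

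\bibitem[QRSW26]{QRSW26} Y.~Qi, L.-H.~Robert, J.~Sussan, and E.~Wagner. Colored Khovanov homology theories at prime roots of unity. arXiv:2610.01122.

\bibitem[QS20]{QS} Y.~Qi and J.~Sussan. On some $p$-differential graded link homologies. arXiv:2009.06498.

\bibitem[QSY20]{QSY} Y.~Qi, J.~Sussan, and Y.~Yonezawa. A braid group action on a $p$-DG homotopy category. Preprint, 2020.

\bibitem[Ric89]{Ric} J.~Rickard. Derived categories and stable equivalence. \emph{J. Pure Appl. Algebra}, 61:303--317, 1989.

\bibitem[RW16]{RW} D.~Rose and P.~Wedrich. Deformations of colored $\mathfrak{sl}_N$ link homologies via foams. \emph{Geom. Topol.}, 20:3431--3517, 2016.

\bibitem[TO70]{TO} J.~Tate and F.~Oort. Group schemes of prime order. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 3:1--21, 1970.

\bibitem[Web16a]{Web16a} B.~Webster. Tensor product algebras, Grassmannians and Khovanov homology. In \emph{Physics and mathematics of link homology}, Contemp. Math. 680, 2016.

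\bibitem[Web16b]{Web16b} B.~Webster. Unfurling Khovanov--Lauda--Rouquier algebras. Preprint, 2016.

\bibitem[Web17]{Web17} B.~Webster. Knot invariants and higher representation theory. \emph{Mem. Amer. Math. Soc.}, 250(1191), 2017.

\bibitem[Wed16]{Wed} P.~Wedrich. Exponential growth of colored HOMFLY-PT homology. arXiv:1602.02769.

\bibitem[Yon19]{Yon} Y.~Yonezawa. A $p$-DG deformed Webster algebra of type $A_1$. arXiv:1910.04897.

\end{thebibliography}

\end{document}
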